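\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[hcentering, top=1.5in, total={6in, 8.3in}]{geometry}

\newtheorem{question}{Question}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\SW}{SW}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\id}{id}

\begin{document}

\title[Classifying simply connected symplectic $4$--manifolds]{On the classification problem for simply connected symplectic $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that no algorithm classifies closed, simply connected symplectic $4$--manifolds, either up to symplectomorphism or up to deformation equivalence. More precisely, the word problem of any finitely presented group reduces to recognizing one member of a family of symplectic sums of two fixed manifolds. All members of the family are simply connected and homeomorphic. The proof uses knot surgery to make a link of tori detectable by holomorphic curves, and then finds the word problem in the fundamental group of the complement of the link.
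\end{abstract}

\maketitle

\section{Introduction}

It has been known since the work of Markov \cite{Markov58} that closed $4$--manifolds cannot be classified by an algorithm. The obstruction is the fundamental group, and Gompf \cite{Gompf95} showed that every finitely presented group already occurs among closed symplectic $4$--manifolds. Attempts at classification have therefore concentrated on simply connected manifolds, where there are positive results. There is an algorithm that decides whether two closed, simply connected $4$--manifolds are homeomorphic \cite{Algorithms24, Freedman82}, and in dimensions above four there is one for diffeomorphism \cite{NW99}.

The corresponding problem in symplectic topology is the following.
\begin{question}\label{q1}
Is there an algorithm that decides whether two closed, simply connected symplectic $4$--manifolds are symplectomorphic?
\end{question}
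\noindent
One often prefers a coarser relation. We call $(X,\omega)$ and $(X',\omega')$ \emph{deformation equivalent} if there is a diffeomorphism $f\colon X\to X'$ such that $f^*\omega'$ is joined to $\omega$ by a path of symplectic forms.
\begin{question}\label{q2}
Is there an algorithm that decides whether two closed, simply connected symplectic $4$--manifolds are deformation equivalent?
\end{question}

\subsection{Undecidability}
We answer both questions in the negative.

\begin{theorem}\label{thm:main}
Let $\Gamma$ be a finitely presented group and $F$ the free group on its generators. There are closed symplectic $4$--manifolds $X'$ and $X''$, each containing a symplectic copy of a surface $S$ with trivialized normal bundle, and an action $w\mapsto\phi_w$ of $F$ on $S$ by area preserving diffeomorphisms, such that the symplectic sums
\[
X_w=X'\#_{\phi_w}X''
\]
have the following properties.
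\begin{enumerate}
\item The $X_w$ are simply connected and all homeomorphic.
\item If $w=w'$ in $\Gamma$, then $X_w$ and $X_{w'}$ are symplectomorphic.
\item If $w\neq1$ in $\Gamma$, then $X_w$ is not deformation equivalent to $X_1$.
\item The words $w$ for which $X_w$ lies in a given deformation class represent only finitely many elements of $\Gamma$.
\end{enumerate}
\end{theorem}

Taking $\Gamma$ to have unsolvable word problem \cite{Boone59, Novikov55} gives the following.

\begin{corollary}\label{cor:undecidable}
For a suitable family as in Theorem~\ref{thm:main}, no algorithm takes a word $w$ and decides whether the closed, simply connected symplectic $4$--manifold $X_w$ is symplectomorphic to $X_1$. The same holds for deformation equivalence.
\end{corollary}

\begin{remark}
In Corollary~\ref{cor:undecidable} a manifold is specified by a gluing map between two fixed pieces, written as a word in finitely many fixed diffeomorphisms. This is the precise sense in which we answer Questions~\ref{q1} and~\ref{q2}. The answer carries over to any encoding of symplectic manifolds in which these sums can be written down effectively.
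\end{remark}

We do not know whether the $X_w$ are diffeomorphic to one another, and so we do not settle the smooth version of Question~\ref{q1}. We do obtain an alternative.

\begin{corollary}\label{cor:alternative}
At least one of the following is true.
\begin{enumerate}
\item No algorithm decides whether two homeomorphic, triangulated, closed, simply connected $4$--manifolds are diffeomorphic.
\item Some closed, simply connected $4$--manifold carries infinitely many symplectic forms, no two of which are deformation equivalent.
\end{enumerate}
\end{corollary}

There are several earlier results related to Questions~\ref{q1} and~\ref{q2}. Markov's theorem has been sharpened many times; see \cite{FHK26} for a detailed account and \cite{KLR26} for recent improvements. In that construction the manifold to be recognized can be simply connected, but the manifolds it is compared with are told apart from it by their fundamental groups. Seidel \cite{Seidel08} and McLean \cite{McLean11} proved undecidability results for symplectic structures on simply connected manifolds. Their examples are open and of high dimension, and are distinguished by symplectic homology. Liberman and Teicher \cite{LT05} showed that Hurwitz equivalence of braid factorizations is undecidable, which concerns monodromy data rather than the symplectic manifolds such data can describe. We know of no earlier undecidability theorem for closed, simply connected symplectic manifolds in any dimension.

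Simply connected symplectic $4$--manifolds of a given homeomorphism type are usually distinguished by their Seiberg--Witten invariants, as in \cite{FS98}, or by the position of the canonical class among the basic classes, as in \cite{MT99}. These are finite sets of vectors in a lattice, and our proof needs nonabelian information. The idea of seeking it in the complement of a symplectic curve appears in work of Auroux, Donaldson, Katzarkov and Yotov \cite{ADKY04} on branch curves in the projective plane. We use tori in the manifold itself.

\subsection{Knot surgery and links of tori}
Our starting point is the method by which Etnyre, Min and Mukherjee \cite{EMM22} construct exotic symplectic caps. They close off a boundary component with a simply connected symplectic piece containing a suitable torus, and then apply Fintushel--Stern knot surgery \cite{FS98} to the torus with fibered knots. This preserves the topology and the existence of a symplectic form, but it multiplies a nonzero polynomial invariant by the Alexander polynomial of the knot. A factorization argument of Sunukjian \cite{Sunukjian15} shows that no diffeomorphism can hide the new factor.

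We attach many such pieces along $3$--tori and use a different knot in each. The factorization then singles out the homology class of each torus. To recover the position of the tori as well, we refine Taubes' count of holomorphic curves \cite{Taubes96}.

Let $(X,\omega)$ be a closed, simply connected symplectic $4$--manifold. Call a tuple $\bA=(A_1,\ldots,A_m)$ of distinct primitive classes in $H_2(X)$ \emph{admissible} if $c_1(A_i)=0$ and $A_i\cdot A_j=0$ for all $i$ and $j$. A \emph{link} is an ordered tuple of disjoint, oriented, smoothly embedded tori.

\begin{theorem}\label{thm:links}
Let $\bA$ be admissible. For a generic compatible almost complex structure $J$ there are finitely many tuples $(C_1,\ldots,C_m)$ of embedded $J$--holomorphic tori with $[C_i]=A_i$, and each is a link. The formal sum of their isotopy classes with $\Z/2$ coefficients,
\[
\cL(X,\bA)=\sum\,[(C_1,\ldots,C_m)],
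\]
does not depend on $J$ and does not change when $\omega$ moves in a path of symplectic forms.
\end{theorem}

The proof is the usual cobordism argument, carried out while remembering isotopy classes. That the Alexander polynomial of a fibered knot counts holomorphic tori is known from the work of Ionel and Parker \cite{IP99}. We will perform the surgeries on tori of very small area, which traps these holomorphic tori in the surgery regions. The links in $\cL(X_w,\bA)$ are then known well enough to study their complements, and the word $w$ appears there as the conjugacy class of a meridian.

\subsection*{Organization.} Section~\ref{background} collects the results we quote, and Theorem~\ref{thm:links} is proven in Section~\ref{counting}. In Section~\ref{bundle} we encode $\Gamma$ in a surface bundle. In Section~\ref{caps} we build the $X_w$ from this bundle and locate their holomorphic tori. Theorem~\ref{thm:main} and Corollary~\ref{cor:alternative} are proven in Section~\ref{complements}.

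\section{Symplectic sums, knot surgery, and Gromov invariants}\label{background}

We refer to \cite{GS99} for $4$--manifolds and to \cite{MS12, Wendl18} for holomorphic curves. Homology has integer coefficients, almost complex structures are compatible with the symplectic form, and area means symplectic area.

Two symplectic $4$--manifolds can be summed along symplectic surfaces with trivial normal bundles, using any area preserving identification of the surfaces and any normal framings \cite{Gompf95}. The forms are unchanged outside arbitrarily small neighborhoods of the surfaces. We will sum with the elliptic surfaces $E(n)$ along a regular fiber, rescaling the form on $E(n)$ to match areas. The complement of this fiber is simply connected, and $E(n)$ has signature $-8n$. Symplectic tori will come from the following observation.

\begin{lemma}[Gompf {\cite[Lemma~1.6 and its proof]{Gompf95}}]\label{lem:perturb}
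Consider finitely many disjoint, oriented Lagrangian tori in a closed symplectic $4$--manifold $(X,\omega)$, and a closed $2$--form $\eta$ with positive integral on each. After changing $\eta$ by an exact form supported near the tori, the form $\omega+\eps\eta$ is symplectic and makes the tori symplectic for all small $\eps>0$.
\end{lemma}

Let $R\subset X$ be a torus with a normal framing and $K\subset S^3$ a knot. The result of \emph{knot surgery} is
\[
X_K=(X\setminus\nu R)\cup\bigl(S^1\times(S^3\setminus\nu K)\bigr).
\]
Here the longitude of $K$ is glued to the meridian of $R$, and the product of $S^1$ with the meridian of $K$ is glued to the push-off of $R$. The new piece has the homology of $T^2\times D^2$, and there is a natural identification $H_2(X_K)=H_2(X)$. If $R$ is symplectic and $K$ is fibered, then $X_K$ is a symplectic sum \cite{FS98}. It thus has a symplectic form that agrees with the old one outside an arbitrarily small neighborhood of $R$.

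For $X$ closed and simply connected with $b_2^+>1$, write $t_A$ for the element of $\Z[H_2(X)]$ given by a class $A$, and set
\[
\SW_X=\sum_A\SW(\mathfrak{s}_0+PD(A))\,t_A.
\]
Up to multiplication by a unit, which we denote by $\doteq$, this Laurent polynomial is independent of the $\mathrm{Spin}^c$ structure $\mathfrak{s}_0$.

\begin{theorem}[Fintushel--Stern \cite{FS98}, {\cite[Lecture~3]{FS09}}]\label{thm:FS}
If $X$ is as above and $X\setminus R$ is simply connected, then $\SW_{X_K}\doteq\Delta_K(t_{[R]})\cdot\SW_X$.
\end{theorem}

Now suppose that $X$ is also symplectic. Taubes' Gromov invariant $\Gr(A)$ is a weighted count, for generic $J$, of collections of disjoint, connected, embedded $J$--holomorphic curves with positive multiplicities and total class $A$ \cite{Taubes96}. It is a deformation invariant, and $\Gr(0)=1$. When $A\cdot A=c_1(A)=0$ no point constraints are imposed, and each embedded holomorphic torus in the class $A$, taken with multiplicity one, contributes $\pm1$.

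\begin{theorem}[Taubes \cite{Taubes99}]\label{thm:Taubes}
The sum $\Gr_X=\sum_A\Gr(A)\,t_A$ is finite, and $\Gr_X\doteq\SW_X$.
\end{theorem}

Notice that every nonconstant term of $\Gr_X$ has positive area. Lastly, we need the monotonicity lemma.

\begin{lemma}[see {\cite[Section~4.3]{Sikorav94}}]\label{lem:monotone}
Let $(Y,\omega)$ be a compact symplectic manifold with the metric given by a compatible $J_0$, and let $\rho>0$. There are $\hbar,\kappa>0$ with the following property. Let $D$ be a ball of radius $\rho$ in the interior of $Y$, and $(\omega',J)$ a compatible pair on $D$ within $C^2$--distance $\kappa$ of $(\omega,J_0)$. Then a properly embedded $J$--holomorphic curve in $D$ through the center has $\omega'$--area at least $\hbar$.
\end{lemma}

\section{Counting links of tori}\label{counting}

\begin{proof}[Proof of Theorem~\ref{thm:links}]
Embedded $J$--holomorphic tori in the classes $A_i$ and $A_j$, with $i\neq j$, are distinct and have intersection number zero. By positivity of intersections they are disjoint, so each tuple is a link.

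Let $\omega_t$, $t\in[0,1]$, be a path of symplectic forms, and let $J_0$ and $J_1$ be generic for $\omega_0$ and $\omega_1$. Join them by a generic path of $\omega_t$--compatible structures $J_t$. The parametrized moduli space of simple curves of genus $g$ in a class $B$ is then a manifold of dimension $2(g-1+c_1(B))+1$; see \cite[Chapter~2]{Wendl18}. So every simple $J_t$--holomorphic curve satisfies
\begin{equation}\label{eq:index}
c_1(B)\geq1-g.
\end{equation}
Let $\cM_i$ be the space of pairs $(t,C)$, where $C$ is a simple $J_t$--holomorphic curve of genus one in the class $A_i$. Such a curve is embedded by the adjunction formula. The space $\cM_i$ is a $1$--manifold. Its boundary is the preimage of $\{0,1\}$ under the projection $\pi_i\colon\cM_i\to[0,1]$, and $\pi_i$ is a submersion there.

We claim that $\cM_i$ is compact. By Gromov compactness any sequence has a subsequence converging to a stable map of arithmetic genus one. Each nonconstant component of the limit covers a simple curve of genus at most one. Since $c_1(A_i)=0$, inequality~\eqref{eq:index} shows that none of these simple curves is a sphere. Hence the limit has a nonconstant component of genus one. Any other components would form trees of constant spheres, which stability excludes. The limit is therefore a map from a smooth torus, and it is simple because $A_i$ is primitive. This proves the claim, and with it the finiteness statement.

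By compactness there is a $\lambda>0$ such that the tori of $(t,C)\in\cM_i$ and $(t',C')\in\cM_j$ are disjoint whenever $i\neq j$ and $|t-t'|<\lambda$. Perturb each $\pi_i$ by less than $\lambda/2$, away from the boundary, to a Morse function $\pi_i'$ that maps the interior into $(0,1)$. We may assume that no two of these functions share a critical value. The fiber product of the $\pi_i'$ over $[0,1]$ is then a compact $1$--manifold. It parametrizes a smooth family of links, and its boundary consists of the tuples for $J_0$ and the tuples for $J_1$. The two ends of each arc are isotopic links, so the two sums agree modulo $2$.
\end{proof}

\section{A surface bundle}\label{bundle}

Fix a presentation $\Gamma=\langle x_1,\ldots,x_k\mid e_1,\ldots,e_l\rangle$ and let $F$ be the free group on the $x_i$. Following Mihailova \cite{Mihailova58}, consider
\[
H=\{(w,w')\in F\times F: w=w'\text{ in }\Gamma\}.
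\]
This group is generated by the finitely many elements $(x_i,x_i)$ and $(e_j,1)$. Setting $\phi_w=(w,1)$, we have
\begin{equation}\label{eq:coset}
H\phi_w=H\phi_{w'}\quad\text{if and only if}\quad w=w'\text{ in }\Gamma.
\end{equation}

Embed $F$ in $\SL_2(\Z)$ so that every nontrivial element is hyperbolic, for example as a subgroup of a Schottky group. Since $F$ is free, the embedding lifts to an action on a one-holed torus by area preserving diffeomorphisms supported in the interior. Two copies give an action of $F\times F$ on a one-holed surface $\Sigma_1$ of genus two. Let $V=H_1(\Sigma_1)=\Z^2\oplus\Z^2$, and let $u\subset\Sigma_1$ be an oriented simple closed curve whose class has a nonzero component in each summand. A hyperbolic matrix fixes no nonzero vector, so
\begin{equation}\label{eq:stab}
\text{the stabilizer of $[u]$ in $F\times F$ is trivial.}
\end{equation}

Choose a closed oriented surface $S'$ with a surjection $\sigma\colon G=\pi_1(S')\to H$. Let $g_1,\ldots,g_n$ generate $G$. Through $\sigma$ we regard $V$ as a $G$--module, and we set
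\[
M=\Z[G]\oplus V.
\]
Two elements of $M$ are conjugate in $M\rtimes G$ exactly when they lie in the same $G$--orbit. This way of turning Mihailova's subgroup into a conjugacy problem goes back to Miller \cite{Miller71}; the version with $\Z^4$ is in \cite{BMV10}. We have added the summand $\Z[G]$ in order to compare several conjugating elements with each other.

\begin{proposition}\label{prop:fiber}
There is a closed surface $S$ with an area form, containing $\Sigma_1$ and a disjoint one-holed torus $\Sigma_0$, together with area preserving diffeomorphisms $\alpha_1,\ldots,\alpha_n,\beta$ that are the identity on $\Sigma_0$, and a homomorphism $\Psi\colon\pi_1(S,p)\to M\rtimes G$, where $p\in\Sigma_0$, such that the following hold.
\begin{enumerate}
\item The commutator $[\alpha_s,\beta]$ preserves $\Sigma_1$ and restricts there to $\sigma(g_s)$.
\item The homomorphism $\Psi$ is invariant under $\beta$ and all the $\alpha_s$.
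\item There are a one-holed genus three surface $S_1\subset S$ containing $\Sigma_0\cup\Sigma_1$ and a nonseparating curve $z\subset\Sigma_0$ such that $\Psi$ sends a loop in $S_1$ with class $a[z]+v$, where $a\in\Z$ and $v\in V$, to $(a,v)\in M$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose three disjoint disks inside a larger disk $D\subset S'$. Form $S$ by replacing them with $\Sigma_0$, $\Sigma_1$, and a second copy $\Sigma_2$ of $\Sigma_1$, and let $p\in\partial\Sigma_0$. Give $S$ an area form that restricts to the given one on $\Sigma_1$ and $\Sigma_2$. Let $S_1$ be a neighborhood of the union of $\Sigma_0$, $\Sigma_1$, and an arc in $D$ joining them.

Collapsing each $\partial\Sigma_i$ to a point turns $S$ into $S'$ with three closed surfaces $\widehat\Sigma_i$ attached at points. Using paths in $D$, we obtain a surjection
\[
\pi_1(S,p)\to G*\pi_1(\widehat\Sigma_0)*\pi_1(\widehat\Sigma_1)*\pi_1(\widehat\Sigma_2).
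\]
We define $\Psi$ on the free product. On $G$ it is the inclusion. On $\pi_1(\widehat\Sigma_0)=\Z^2$ it sends $z$ to $(1,0)$ and a dual curve to zero. On each of the last two factors it sends $x$ to $(0,[x])$. This gives~(3).

Let $\beta$ be the half twist in $D$ that exchanges $\Sigma_1$ and $\Sigma_2$ by their identification and fixes $\Sigma_0$. It exchanges the last two free factors and so preserves $\Psi$.

Next, push the disk of $\Sigma_1$ around a loop in $S'$ that avoids the other two disks, returning it by the identity. This gives a diffeomorphism of $S$ that is the identity on all three $\Sigma_i$. It conjugates the factor $\pi_1(\widehat\Sigma_1)$ by an element of $G$ and fixes the other factors. Choose the loop so that the conjugation is $x\mapsto g_s^{-1}xg_s$, and let $\alpha_s$ be the composition of this diffeomorphism with $\sigma(g_s)$, acting on $\Sigma_1$. For $x\in\pi_1(\widehat\Sigma_1)$ we find
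\[
\Psi(\alpha_s(x))=g_s^{-1}\cdot(0,\sigma(g_s)[x])=(0,[x]),
\]
which proves~(2). Since $\alpha_s$ is $\sigma(g_s)$ on $\Sigma_1$ and the identity on $\Sigma_2$, the map $\alpha_s\beta\alpha_s^{-1}\beta^{-1}$ is $\sigma(g_s)$ on $\Sigma_1$, proving~(1). Finally, Moser's argument makes these diffeomorphisms area preserving by isotopies fixed on the $\Sigma_i$.
\end{proof}

We extend the action of $F\times F$ from $\Sigma_1$ to $S$ by the identity. Let $v_1,\ldots,v_8$ be the elements of a basis of $V$ and their negatives. The classes $[z]+v_j$ are primitive in $H_1(S_1)$, so we may choose oriented, nonseparating simple closed curves $r_0,\ldots,r_q$ in $S$ as follows:
\begin{itemize}
\item $r_0=u$;
\item $r_j\subset S_1$ has class $[z]+v_j$ for $1\leq j\leq8$, and $r_9=z$;
\item $r_{10},\ldots,r_{15}$ lie in $S_1$ and normally generate $\pi_1(S_1)$;
\item $r_{16},\ldots,r_{q-2n}$ normally generate $\pi_1(S)$;
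\item the last $2n$ curves are all equal to $z$.
\end{itemize}

Let $B$ be the union of a planar surface $B_*$ and one-holed tori $Q_0,\ldots,Q_q$, which we call \emph{handles}. Take standard generators $a_j,b_j$ of $\pi_1(B)$, based on $\partial Q_0$, so that $[a_j,b_j]$ is a loop in $B_*$ around $Q_j$. We also write $a_j$ and $b_j$ for the corresponding simple closed curves in $Q_j$, which meet once. Send the generators of the last $2n$ handles to
\[
(\alpha_1,\beta),\ (\beta,\alpha_1),\ \ldots,\ (\alpha_n,\beta),\ (\beta,\alpha_n),
\]
and all the other generators to the identity. The commutators cancel in pairs, so this is the holonomy of a flat bundle
\[
S\to W\to B.
\]
The area form of $S$ defines a closed $2$--form on $W$. Adding the pullback of an area form on $B$ makes $W$ symplectic.

We trivialize $W$ by parallel transport over a one-holed subsurface containing the handles $Q_0,\ldots,Q_{q-2n}$ and no others. Inside this subsurface choose a one-holed surface $B_1$ containing just the handles $Q_0,\ldots,Q_{15}$. The bundle also contains the product $B\times\Sigma_0$. The section $B\times\{p\}$ gives $\pi_1(W)=\pi_1(S)\rtimes\pi_1(B)$, so by Proposition~\ref{prop:fiber}(2) we can extend $\Psi$ to
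\begin{equation}\label{eq:Psi}
\Psi\colon\pi_1(W)\to M\rtimes G,\qquad\Psi(\pi_1(B))=1.
\end{equation}

\begin{lemma}\label{lem:slide}
For each $h\in H$ there is a symplectomorphism of $W$ that is the identity over $Q_1,\ldots,Q_q$ and equals $\id\times h$ on $Q_0\times\Sigma_1$.
\end{lemma}

\begin{proof}
Replace $Q_0$ by a disk $D_0$; the flat bundle extends over the new base. Given a loop in $B_*$, choose an isotopy of the base that is fixed on the other handles, drags $D_0$ around the loop, and ends at a map equal to the identity near $D_0$. By Moser's argument we may assume that the final map preserves area.

Lift the isotopy by parallel transport. The final lifted map preserves the flat connection and the fiberwise area form, so it is a symplectomorphism. It is the identity over the other handles. Near $D_0\times S$ it is $\id\times\psi$, where $\psi$ is parallel transport around the loop, so we may put $Q_0$ back and extend by $\id\times\psi$. As the loop varies, $\psi$ ranges over the group generated by the $[\alpha_s,\beta]$. The lemma now follows from Proposition~\ref{prop:fiber}(1).
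\end{proof}

\section{Simply connected caps}\label{caps}

We now construct a symplectic manifold $X_\phi$ for each $\phi\in F\times F$, and we set $X_w=X_{\phi_w}$. All the changes to $W$ take place over the interiors of the handles. Those over $Q_1,\ldots,Q_q$ do not depend on $\phi$. Those over $Q_0$ are chosen once, for $\phi=1$, inside the interior of $Q_0\times\Sigma_1$, and are then transported by $\id\times\phi$. In particular, the curve $r_0$ becomes $\phi(u)$.

Let $O\subset B_*$ be an open annulus parallel to $\partial Q_0$. We call $O\times S$ the \emph{neck}. At every stage, cutting along the middle of the neck gives two symplectic pieces that do not depend on $\phi$, and the pieces are glued by $\id\times\phi$. Closing each piece with $D^2\times S$ exhibits $X_w$ as a sum $X'\#_{\phi_w}X''$, as in Theorem~\ref{thm:main}. The construction has four steps.

\medskip
\noindent{\bf Step 1.} {\em Kill the fundamental group.}

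This is Gompf's procedure \cite{Gompf95}. For each handle $Q_j$ take four parallel copies $r_j^1,\ldots,r_j^4$ of $r_j$, in this order, and consider
\[
a_j\times r_j^1,\quad a_j\times r_j^2,\quad b_j\times r_j^3,\quad b_j\times r_j^4.
\]
For the last $2n$ handles these products lie in $B\times\Sigma_0$. We obtain disjoint Lagrangian tori, which we list as $T_i=c_i\times\gamma_i$ for $i=1,\ldots,m$.

Let $d_j\subset Q_j$ be a curve meeting $a_j$ and $b_j$ once each, and let $r_j^*$ be a curve meeting $r_j$ once. We take $r_0^*$ in $\Sigma_1$, and $r_j^*$ in $\Sigma_0$ for the last $2n$ handles. The torus $d_j\times r_j^*$ meets each of the four tori over $Q_j$ once. Applying Lemma~\ref{lem:perturb} to the sum of Thom forms of these dual tori makes all the $T_i$ symplectic.

Now sum with a copy of $E(2)$ along each $T_i$. If the resulting signature, which is independent of $\phi$, is divisible by $16$, use $E(3)$ instead for one torus over $Q_1$. Call the result $(Z_\phi,\omega)$. A product neighborhood $T_i\times D^2$ has been replaced by a simply connected manifold $N_i$, which we call a \emph{cap}. Its boundary is a $3$--torus with circle factors $c_i$, $\gamma_i$ and the meridian $\mu_i$ of $T_i$.

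\medskip
\noindent{\bf Step 2.} {\em Find a Lagrangian torus in each cap.}

In a collar of $\partial N_i$ the symplectic form is the product form on $T_i\times(\text{annulus})$. Thus the rim torus $R_i=c_i\times\mu_i$, pushed into the collar, is Lagrangian. We frame it by its parallel copies in the collar.

The complement of $R_i$ in the collar is the product of $c_i\times\mu_i$ with a punctured annulus. The inner boundary of the collar bounds a simply connected manifold. Van Kampen's theorem therefore gives
\begin{equation}\label{eq:cap}
\pi_1(N_i\setminus R_i)=\Z,
\end{equation}
where the boundary loops $c_i$ and $\mu_i$ are trivial, and the boundary loop $\gamma_i$ is a generator and a meridian of $R_i$.

Consider the four caps over a handle $Q_j$, and temporarily number them $1,\ldots,4$. For $i=1,2,3$, take the annulus between $r_j^i$ and $r_j^{i+1}$ in the fiber over the point $a_j\cap b_j$, and close it up with singular disks in $N_i$ and $N_{i+1}$. This gives a class $\delta_i$. It has intersection number $\pm1$ with $R_i$ and $R_{i+1}$, and zero with all other rim tori. We can choose the orientations so that the classes $A_i=[R_i]$ pair with $(\delta_1,\delta_2,\delta_3)$ as
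\[
(1,0,0),\quad(1,1,0),\quad(0,1,1),\quad(0,0,1).
\]
Doing this for every handle, we see that $A_1,\ldots,A_m$ are primitive and distinct. Let $\eta$ be a closed $2$--form dual to the sum, over all handles, of the classes $\delta_1+\delta_3$, and supported near these cycles. Then $\int_{R_i}\eta=1$ for all $i$. After adjusting $\eta$ as in Lemma~\ref{lem:perturb}, each $R_i$ is a symplectic torus of area $\eps$ for $\omega_\eps=\omega+\eps\eta$, provided $\eps$ is small.

\medskip
\noindent{\bf Step 3.} {\em Choose $\eps$ independently of $\phi$.}

Let $(Y,\omega)$ be the compact manifold obtained by cutting $Z_\phi$ along the middle of the neck. It does not depend on $\phi$, and neither does $\eta$. Fix a compatible $J_0$ on $Y$. Choose open tubular neighborhoods $U_i'$ and $U_i$ of $R_i$ in the collar of $\partial N_i$, with the closure of $U_i'$ contained in $U_i$. Choose $\rho>0$ so that
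\begin{itemize}
\item balls of radius $\rho$ centered outside the neck miss its middle third, and
\item balls of radius $\rho$ centered outside $U_i$ miss $U_i'$.
\end{itemize}
Let $\hbar$ and $\kappa$ be given by Lemma~\ref{lem:monotone}. Fix $\eps>0$ smaller than both $\hbar$ and the area of $S$. We also take it small enough that Step~2 applies and that $\omega_\eps$ has a compatible $J_\eps$ on $Y$ with $(\omega_\eps,J_\eps)$ within $\kappa/2$ of $(\omega,J_0)$. From now on $Z_\phi$ carries the form $\omega_\eps$.

\medskip
\noindent{\bf Step 4.} {\em Perform knot surgery in the caps.}

The curves $c_i$ and $\gamma_i$ normally generate $\pi_1(W)$, so $Z_\phi$ is simply connected. The $A_i$ span an isotropic subspace of rank at least three, so the intersection form is indefinite and $b_2^+>1$. Thus $\Gr_{Z_1}$ is a nonzero element of the unique factorization domain $\Z[H_2(Z_1)]$.

Choose distinct odd primes $p_1,\ldots,p_m$, each larger than the number of terms in any irreducible factor of $\Gr_{Z_1}$. Let $K_i$ be the $(2,p_i)$--torus knot. It is fibered, and its Alexander polynomial
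\[
\Delta_i(t)=1-t+t^2-\cdots+t^{p_i-1}
\]
is irreducible. Define $X_\phi$ by symplectic knot surgery on each $R_i$ with the knot $K_i$, performed inside $U_i'$.

Write $\widehat N_i$ and $\widehat U_i$ for the results of the surgery on $N_i$ and $U_i$. The group $H_2(\widehat U_i)=\Z$ is generated by a push-off of $R_i$. This generator has area $\eps$, and we continue to denote it and its image in $H_2(X_\phi)$ by $A_i$. The tuple $\bA=(A_1,\ldots,A_m)$ is admissible. This completes the construction.

\begin{proposition}\label{prop:topology}
The caps $\widehat N_i$ and the manifolds $X_\phi$ are simply connected, and the $X_\phi$ are all homeomorphic. If $h\in H$, then $X_{h\phi}$ is symplectomorphic to $X_\phi$.
\end{proposition}

\begin{proof}
The loops on the push-off of $R_i$ are trivial in the group~\eqref{eq:cap}. They normally generate the fundamental group of $S^1\times(S^3\setminus\nu K_i)$, so that group dies in $\widehat N_i$. In particular the meridian of $R_i$ dies, and it generates~\eqref{eq:cap}. Hence $\widehat N_i$ is simply connected, and so is $X_\phi$, for the same reason as $Z_\phi$.

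The Euler characteristic and signature of $X_\phi$ do not depend on $\phi$. The signature is not divisible by $16$, so the intersection form is odd by Rokhlin's theorem. It is also indefinite, and Freedman's theorem \cite{Freedman82} shows that the $X_\phi$ are homeomorphic.

The symplectomorphism of Lemma~\ref{lem:slide} carries all the data used to build $X_\phi$ to the data used to build $X_{h\phi}$. This gives the last statement.
\end{proof}

Call a link $(C_1,\ldots,C_m)$ in $X_\phi$ \emph{confined} if each $C_i$ lies in $\widehat U_i$ and represents the generator $A_i$ of $H_2(\widehat U_i)$. We make no assumption on how $C_i$ is knotted in $\widehat U_i$.

\begin{proposition}\label{prop:curves}
For every $\phi$ the following hold.
\begin{enumerate}
\item $\Gr_{X_\phi}=\Gr_{Z_\phi}\cdot\prod_i\Delta_i(t_{A_i})$, and $\Gr(A_i)=-1$ in $X_\phi$ for each $i$.
\item $\cL(X_\phi,\bA)\neq0$, and every isotopy class occurring in it contains a confined link.
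\end{enumerate}
\end{proposition}

\begin{proof}
We start with $Z_\phi$. Choose an almost complex structure equal to $J_\eps$ outside the middle third of the neck, and perturb it slightly to a generic one. By Step~3, a closed embedded holomorphic curve that is not contained in the neck has area at least $\hbar$. The form on the neck is a product, so a closed curve contained in the neck has area a positive multiple of the area of $S$. In both cases the area exceeds $\eps$. Thus
\begin{equation}\label{eq:gap}
\Gr_{Z_\phi}=1+(\text{terms of area greater than }\eps).
\end{equation}

We apply Theorem~\ref{thm:FS} to the $R_i$ one at a time. At each stage the complement of $R_i$ is simply connected, because by~\eqref{eq:cap} its meridian is $\gamma_i$, and this loop is killed by any other cap over the same handle. Together with Theorem~\ref{thm:Taubes}, this proves the formula in~(1) up to a unit.

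By the adjunction inequality, every class occurring in $\Gr_{Z_\phi}$ has zero intersection with all the $A_i$. It can therefore be represented outside the $U_i$, and has the same area in $X_\phi$ as in $Z_\phi$. So both sides of the formula are $1$ plus terms of positive area, and the unit is $1$. The $A_i$ are distinct and all have area $\eps$, so~\eqref{eq:gap} shows that the coefficient of $t_{A_i}$ is $-1$.

Now choose an almost complex structure on $X_\phi$ that equals $J_\eps$ outside the middle third of the neck and the regions replacing the $U_i'$. Perturb it slightly to a generic $J$. Let $C$ be a connected embedded $J$--holomorphic curve of area at most $\eps$. By Step~3 it lies in the union of the neck and the $\widehat U_i$. These open sets are disjoint, and as before $C$ cannot lie in the neck. Hence $C\subset\widehat U_j$ for some $j$. Its area is then a positive multiple of $\eps$, so it equals $\eps$, and $C$ represents the generator $A_j$.

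It follows that any collection counted by $\Gr(A_i)$ is a single curve of multiplicity one. This curve lies in $\widehat U_i$ because the $A_j$ are distinct, and it is a torus by the adjunction formula. By~(1), the number of embedded $J$--holomorphic tori in the class $A_i$ is odd. So the sum defining $\cL(X_\phi,\bA)$ has an odd number of terms, and each of them is a confined link.
\end{proof}

\section{Complements of links}\label{complements}

It remains to show that a confined link remembers the coset $H\phi$. We only need homological information inside each cap.

\begin{lemma}\label{lem:meridian}
If $(C_1,\ldots,C_m)$ is confined, then $H_1(\widehat N_i\setminus C_i)=\Z$ is generated by the meridian of $C_i$. The boundary loops $c_i$ and $\mu_i$ are zero in this group, and $\gamma_i$ equals the meridian up to a sign that depends only on $i$.
\end{lemma}

\begin{proof}
Since $H_1(\widehat N_i)=0$, there is an exact sequence
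\[
H_2(\widehat N_i)\to\Z\to H_1(\widehat N_i\setminus C_i)\to0.
\]
The first map is intersection with $C_i$, and the second sends $1$ to the meridian. The torus $C_i$ is homologous to the boundary torus $c_i\times\mu_i$, oriented as in Step~2, so the first map is zero. The class of a boundary loop is the intersection number of $C_i$ with a $2$--chain bounded by the loop. Up to a universal sign, this is the intersection number of the loop with $c_i\times\mu_i$ in $\partial\widehat N_i$.
\end{proof}

From now on we orient the meridian of $C_i$ so that it is homologous to $\gamma_i$.

\begin{proposition}\label{prop:coset}
Suppose that an orientation preserving diffeomorphism $f\colon X_\phi\to X_\psi$ carries a confined link $L$ to a confined link $L'$, respecting order and orientations. Then $H\phi=H\psi$.
\end{proposition}

\begin{proof}
We construct a homomorphism on the complement of $L'$, find a relation in the complement of $L$, and apply the first to the second.

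The complement of the caps in $X_\psi$ is a subset of $W$, so~\eqref{eq:Psi} defines $\Psi$ on its fundamental group. On $\partial\widehat N_i$ this homomorphism kills $\mu_i$. It also kills $c_i$, which is freely homotopic in $W$ to a loop in the section. By Lemma~\ref{lem:meridian} it therefore extends over $\widehat N_i\setminus L'$ through the first homology of that space. Van Kampen's theorem gives
\[
\Psi'\colon\pi_1(X_\psi\setminus L')\to M\rtimes G,
\]
sending the $i$th meridian to a conjugate of $\Psi(\gamma_i)$. By Proposition~\ref{prop:fiber}(3), the meridians over $Q_0$, over $Q_j$ for $1\leq j\leq8$, and over $Q_9$ are sent into the $G$--orbits of
\begin{equation}\label{eq:values}
(0,\psi[u]),\qquad(1,v_j),\qquad(1,0),
\end{equation}
respectively. By the definition of $\Psi$ every loop in $S_1$ is sent into $M$, and hence so is every meridian over $B_1$.

Let $P\subset X_\phi$ be the result of inserting the caps over $Q_0,\ldots,Q_{15}$ into $B_1\times S_1$. The loops $c_i$ and $\gamma_i$ of these caps normally generate $\pi_1(B_1\times S_1)$, so $P$ is simply connected. Thus $\pi_1(P\setminus L)$ is generated by conjugates of meridians. It follows that $\Psi'\circ f_*$ maps this group into the abelian normal subgroup $M$, and so induces a homomorphism
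\[
\Theta\colon H_1(P\setminus L)\to M.
\]

For $0\leq j\leq9$, let $m_j\in H_1(P\setminus L)$ be the meridian of one component of $L$ over $Q_j$. Write
\[
\phi[u]=\sum_{j=1}^8n_jv_j,\qquad n_j\geq0,\qquad N=\sum_{j=1}^8n_j>0.
\]
In $H_1(B_1\times S_1)$ we then have $\phi[u]+N[z]=\sum_jn_j[r_j]$. In the complement of the tori $T_i$ this relation holds up to multiples of the $\mu_i$, and these vanish in $H_1(P\setminus L)$. Lemma~\ref{lem:meridian} now gives
\[
m_0+Nm_9=\sum_{j=1}^8n_jm_j.
\]
Applying $\Theta$ and using~\eqref{eq:values}, we find elements $k_0,\ldots,k_9\in G$ with
\begin{equation}\label{eq:relation}
k_0\cdot(0,\psi[u])+N\,k_9\cdot(1,0)=\sum_{j=1}^8n_j\,k_j\cdot(1,v_j).
\end{equation}

The first coordinate of~\eqref{eq:relation} reads $Nk_9=\sum_jn_jk_j$ in $\Z[G]$. The $n_j$ are nonnegative, so $k_j=k_9$ whenever $n_j>0$. The second coordinate then reads
\[
\sigma(k_0)\psi[u]=\sigma(k_9)\phi[u].
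\]
By~\eqref{eq:stab} we have $\sigma(k_0)\psi=\sigma(k_9)\phi$. Since $\sigma$ takes values in $H$, this says $H\psi=H\phi$.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Items~(1) and~(2) follow from Proposition~\ref{prop:topology} and~\eqref{eq:coset}.

For~(3), let $f\colon X_\phi\to X_1$ be a deformation equivalence. We first identify the classes $f_*A_i$ by a factorization argument in the spirit of \cite{EMM22, Sunukjian15}. The map $f_*$ carries $\Gr_{X_\phi}$ to $\Gr_{X_1}$, so by Proposition~\ref{prop:curves}(1) the element $\Delta_i(t_{f_*A_i})$ divides
\[
\Gr_{Z_1}\cdot\prod_j\Delta_j(t_{A_j}).
\]
This element is irreducible because $f_*A_i$ is primitive, and it has exactly $p_i$ terms. By the choice of primes in Step~4 it must equal $\Delta_i(t_{A_i})$ up to a unit. Hence $f_*A_i=\pm A_i$. As $\Gr(f_*A_i)\neq0$, the class $f_*A_i$ has positive area, and so $f_*A_i=A_i$.

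By Theorem~\ref{thm:links}, $f$ carries $\cL(X_\phi,\bA)$ to $\cL(X_1,\bA)$. Proposition~\ref{prop:curves}(2) shows that, after an isotopy, $f$ takes a confined link to a confined link. Proposition~\ref{prop:coset} then gives $\phi\in H$. For $\phi=\phi_w$ this means that $w=1$ in $\Gamma$.

For~(4), fix $\psi$. Only finitely many admissible $m$--tuples in $X_\psi$ consist of classes occurring in $\Gr_{X_\psi}$. Let $\mathcal{S}$ be the finite set of isotopy classes that occur in $\cL$ for one of these tuples. For each $\phi$ such that $X_\phi$ is deformation equivalent to $X_\psi$, choose an equivalence $f_\phi$ and a confined link $L_\phi$ occurring in $\cL(X_\phi,\bA)$. The class of $f_\phi(L_\phi)$ lies in $\mathcal{S}$. If $\phi$ and $\phi'$ give the same class, then $H\phi=H\phi'$ by Proposition~\ref{prop:coset}. So only finitely many cosets occur, and~\eqref{eq:coset} finishes the proof.
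\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alternative}]
Let $\Gamma$ have unsolvable word problem. As a smooth manifold, $X_w$ consists of two fixed pieces joined by a chain of mapping cylinders of the maps $\id\times\phi_{x_i}^{\pm1}$ of $S^1\times S$, one for each letter of $w$. Triangulate these finitely many blocks so that they induce one fixed triangulation of $S^1\times S$ on every boundary component. A triangulation of $X_w$ can then be computed from $w$.

Suppose that both statements of the corollary fail. Since the first fails, we can decide whether $X_w$ is diffeomorphic to $X_1$. Since the second fails, Theorem~\ref{thm:main}(4) shows that the words for which this happens represent only finitely many elements of $\Gamma$. Fix words $w_1=1,w_2,\ldots,w_s$ representing these elements without repetition.

Given $w$, test whether $X_w$ is diffeomorphic to $X_1$. If it is not, then $w\neq1$ in $\Gamma$. If it is, enumerate the consequences of the relations until $w$ is shown to equal some $w_j$; then $w=1$ exactly when $j=1$. This solves the word problem of $\Gamma$, a contradiction.
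\end{proof}

\begin{thebibliography}{99}

\bibitem{ADKY04} D.~Auroux, S.~K. Donaldson, L.~Katzarkov, and M.~Yotov, \emph{Fundamental groups of complements of plane curves and symplectic invariants}, Topology \textbf{43} (2004), 1285--1318.

\bibitem{Algorithms24} S.~Bastl, R.~Burke, R.~Chatterjee, et al., \emph{Algorithms in $4$--manifold topology}, arXiv:2411.08775.

\bibitem{BMV10} O.~Bogopolski, A.~Martino, and E.~Ventura, \emph{Orbit decidability and the conjugacy problem for some extensions of groups}, Trans. Amer. Math. Soc. \textbf{362} (2010), 2003--2036.

\bibitem{Boone59} W.~W. Boone, \emph{The word problem}, Ann. of Math. \textbf{70} (1959), 207--265.

\bibitem{EMM22} J.~B. Etnyre, H.~Min, and A.~Mukherjee, \emph{On $3$--manifolds that are boundaries of exotic $4$--manifolds}, arXiv:1901.07964.

\bibitem{FS98} R.~Fintushel and R.~J. Stern, \emph{Knots, links, and $4$--manifolds}, Invent. Math. \textbf{134} (1998), 363--400.

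\bibitem{FS09} R.~Fintushel and R.~J. Stern, \emph{Six lectures on four $4$--manifolds}, Low dimensional topology, IAS/Park City Math. Ser. 15, Amer. Math. Soc., 2009; arXiv:math/0610700.

\bibitem{Freedman82} M.~H. Freedman, \emph{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982), 357--453.

\bibitem{FHK26} S.~Friedl, T.~Hirsch, and M.~Kegel, \emph{The unsolvability of the homeomorphism problem}, arXiv:2603.23630.

\bibitem{Gompf95} R.~E. Gompf, \emph{A new construction of symplectic manifolds}, Ann. of Math. \textbf{142} (1995), 527--595.

\bibitem{GS99} R.~E. Gompf and A.~I. Stipsicz, \emph{$4$--manifolds and Kirby calculus}, Grad. Stud. Math. 20, Amer. Math. Soc., 1999.

\bibitem{IP99} E.-N. Ionel and T.~H. Parker, \emph{Gromov invariants and symplectic maps}, Math. Ann. \textbf{314} (1999), 127--158.

\bibitem{KLR26} M.~Kegel, S.~Y. Li, and Q.~Ren, \emph{Small undecidable groups and unrecognizable $4$--manifolds}, arXiv:2609.10461.

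\bibitem{LT05} E.~Liberman and M.~Teicher, \emph{The Hurwitz equivalence problem is undecidable}, arXiv:math/0511153.

\bibitem{Markov58} A.~A. Markov, \emph{The insolubility of the problem of homeomorphy}, Dokl. Akad. Nauk SSSR \textbf{121} (1958), 218--220.

\bibitem{MS12} D.~McDuff and D.~Salamon, \emph{$J$--holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem{McLean11} M.~McLean, \emph{Computability and the growth rate of symplectic homology}, arXiv:1109.4466.

\bibitem{MT99} C.~T. McMullen and C.~H. Taubes, \emph{$4$--manifolds with inequivalent symplectic forms and $3$--manifolds with inequivalent fibrations}, Math. Res. Lett. \textbf{6} (1999), 681--696.

\bibitem{Mihailova58} K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958), 1103--1105.

\bibitem{Miller71} C.~F. Miller III, \emph{On group-theoretic decision problems and their classification}, Ann. of Math. Stud. 68, Princeton Univ. Press, 1971.

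\bibitem{NW99} A.~Nabutovsky and S.~Weinberger, \emph{Algorithmic aspects of homeomorphism problems}, Tel Aviv Topology Conference: Rothenberg Festschrift, Contemp. Math. 231, Amer. Math. Soc., 1999.

\bibitem{Novikov55} P.~S. Novikov, \emph{On the algorithmic unsolvability of the word problem in group theory}, Trudy Mat. Inst. Steklov. \textbf{44} (1955).

\bibitem{Seidel08} P.~Seidel, \emph{A biased view of symplectic cohomology}, Current developments in mathematics 2006, Int. Press, 2008, 211--253.

\bibitem{Sikorav94} J.-C. Sikorav, \emph{Some properties of holomorphic curves in almost complex manifolds}, Holomorphic curves in symplectic geometry, Progr. Math. 117, Birkh\"auser, 1994, 165--189.

\bibitem{Sunukjian15} N.~Sunukjian, \emph{A note on knot surgery}, J. Knot Theory Ramifications \textbf{24} (2015); arXiv:1310.1842.

\bibitem{Taubes96} C.~H. Taubes, \emph{Counting pseudo-holomorphic submanifolds in dimension $4$}, J. Differential Geom. \textbf{44} (1996), 818--893.

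\bibitem{Taubes99} C.~H. Taubes, \emph{$\mathrm{GR}=\mathrm{SW}$: counting curves and connections}, J. Differential Geom. \textbf{52} (1999), 453--609.

\bibitem{Wendl18} C.~Wendl, \emph{Holomorphic curves in low dimensions}, Lecture Notes in Math. 2216, Springer, 2018.

\end{thebibliography}

\end{document}
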